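\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\HH{\mathbb{H}}
\newcommand{\calM}{{\cal M}}
\newcommand{\calH}{{\cal H}}
\newcommand{\calO}{{\cal O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bom}{\boldsymbol{\omega}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\LJ}{LJ}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\begin{document}
\title{Isoperimetric Inequalities for Arithmetic Manifolds\\
and Topological Expansion Far Above the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
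\maketitle

\begin{abstract}
Quotients of buildings and of symmetric spaces are the main source of high dimensional expanders. The range of dimensions in which they are known to expand is at most linear in the rank.

We show that the rank is not the limit. A division algebra of degree $n$ gives a tower of compact quotients of $SL_n(\R)/SO(n)$, of rank $n-1$ and dimension $N\approx n^2/2$. For prime $n$ we prove that these manifolds are topological expanders in every dimension $d\le(\frac15-o(1))N$. That is, every continuous map to $\R^d$ has a fiber whose volume is linear in the volume of the manifold. In essentially the same range they have linear systoles and their skeleta are bounded degree cosystolic expanders, over every abelian group. For arbitrary $n$ the same holds with $\frac1{10}$ in place of $\frac15$.

The main tool is a Cheeger type inequality in higher degrees, which deduces the expansion of small cochains from the spectrum on functions alone. It also gives congruence hyperbolic $5$-manifolds with linear waist in codimension two.
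\end{abstract}

\tableofcontents

\section{Introduction}

Gromov's waist inequality~\cite{Gromov03} says that a continuous map from a round sphere to $\R^d$ must have a large fiber. His overlap theorem~\cite{Gromov10} says the same about the $d$-skeleton of a large simplex. He asked for arbitrarily large spaces of bounded local geometry in which some fiber always takes up a fixed proportion of the space. For $d=1$ the answer is given by expander graphs.

We study this question for finite covers $M$ of a closed Riemannian manifold $M_0$ of dimension $N$. Fix a smooth triangulation of $M_0$ and lift it to the covers, which thereby become simplicial complexes of bounded degree. Let $M(j)$ be the set of $j$-simplices of $M$, let $M^{(j)}$ be its $j$-skeleton, and let $\calH^j$ be the $j$-dimensional Hausdorff measure.

\begin{definition}\label{def-top}
A family $\calM$ of finite covers of $M_0$ is a family of {\em topological $d$-expanders} if there is $c>0$ such that every $M\in\calM$ has the following two properties.
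\begin{enumerate}
\item (Overlap) For every continuous $f:M^{(d)}\to\R^d$, some point lies in the images of at least $c|M(d)|$ of the $d$-simplices.
\item (Waist) For every continuous $f:M\to\R^d$, some fiber satisfies $\calH^{N-d}(f^{-1}(z))\ge c\vol(M)$.
\end{enumerate}
\end{definition}

The first bounded degree complexes with the overlap property for $d=2$ were found by Kaufman, Kazhdan and Lubotzky~\cite{KKL}, as skeleta of Ramanujan complexes. Evra and Kaufman~\cite{EK} extended this to every $d$. Bounded degree coboundary expanders over $\F_2$ are now known as well, by~\cite{CL} for $d=2$ and by~\cite{OpenAI} for $d\geq3$.

Much less is known for manifolds. Bader and Sauer~\cite{BS1} proved a waist inequality with $d=2$ when $\pi_1(M_0)$ has property (T), and Fr\k{a}czyk and Lowe~\cite{FL1} proved one with $d=2$ for octonionic hyperbolic manifolds. Recently the latter authors~\cite{FL2} treated locally symmetric spaces of split simple groups, for $d$ up to a constant multiple of the rank.

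For a quotient of a building, $d$ cannot exceed the rank, which is its dimension. A symmetric space has many more dimensions than its rank. Still, the rank is the threshold in the general vanishing theorems for lattices~\cite{BBBS}, and in the conjectural picture surveyed in~\cite{BS2}. Our main result is that the real analogues of Ramanujan complexes expand far beyond this threshold, in a fixed proportion of all their dimensions.

Let $D$ be a central division algebra of degree $n$ over $\Q$ with $D\otimes\R\cong M_n(\R)$. Such algebras exist for every $n$. Let $\calO$ be a maximal order of $D$, and let $\Gamma(m)$ be the group of elements of $\calO$ of reduced norm one which are congruent to $1$ modulo $m$. Fix $m_0\ge3$ and put
$$M_0=\Gamma(m_0)\backslash SL_n(\R)/SO(n).$$
This is a closed manifold of rank $n-1$ and dimension $N=\frac12(n-1)(n+2)$. A {\em congruence cover} of $M_0$ is a cover whose fundamental group contains some $\Gamma(m)$. Let $b(n)$ be the largest divisor of $n$ which is smaller than $n$.

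\begin{thm}\label{thm-main}
Let $k\ge1$ be an integer with
\begin{equation}\label{eq-range}
10k<n\,(n-b(n)-2).
\end{equation}
Then the congruence covers of $M_0$ are topological $d$-expanders for every $d\le k+1$.
\end{thm}

The range of $d$ is $(\frac15-o(1))N$ for prime $n$, and at least $(\frac1{10}-o(1))N$ in general. So it has the largest possible order of magnitude. It exceeds the rank for every prime $n\ge13$. For $n=101$, the rank is $100$ and the theorem applies to all $d\le990$.

As in~\cite{KKL}, the theorem comes from an isoperimetric inequality for small cochains. For an abelian group $A$ and a simplicial cochain $\alpha\in C^j(M,A)$, put $\|\alpha\|=|\supp\alpha|/|M(0)|$. We set $C^{-1}=0$.

\begin{definition}\label{def-small}
The family $\calM$ {\em expands small cochains up to degree $k$} if there are $\eta,C>0$ with the following property. For every $M\in\calM$, every abelian group $A$, every $0\le j\le k$ and every $\alpha\in C^j(M,A)$ with $\|\alpha\|\le\eta$, there is $\beta\in C^{j-1}(M,A)$ such that
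$$\|\beta\|\le C\|\alpha\|\qquad\text{and}\qquad\|\alpha-\delta\beta\|\le C\|\delta\alpha\|.$$
\end{definition}

\begin{thm}\label{thm-iso}
If $k\geq1$ satisfies \eqref{eq-range}, then the congruence covers of $M_0$ expand small cochains up to degree $k$.
\end{thm}

Besides Theorem~\ref{thm-main}, this has the following consequences.

\begin{cor}\label{cor-systole}
If $k\geq1$ satisfies \eqref{eq-range}, there is $c>0$ such that the following hold for every congruence cover $M$ and every abelian group $A$.
\begin{enumerate}
\item If $1\le j\le k$, every $j$-cocycle which is not a coboundary has norm at least $c$.
\item If $0\le j<k$, every $\alpha\in C^j(M,A)$ satisfies $\|\delta\alpha\|\ge c\,\dist(\alpha,Z^j(M,A))$.
\item If $1\le j\le k$, the support of every singular cycle with a non-zero class in $H_{N-j}(M,A)$ has $\calH^{N-j}$-measure at least $c\vol(M)$.
\end{enumerate}
\end{cor}

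The first two items say that the $k$-skeleta are cosystolic expanders over $A$.

We deduce Theorem~\ref{thm-iso} from a criterion which is valid for every symmetric space of non-compact type (Theorem~\ref{thm-criterion}). Its hypothesis involves only the spectrum on functions. It is easiest to state for real hyperbolic manifolds. Let $\lambda_1(M)$ be the first positive eigenvalue of the Laplacian on functions.

\begin{thm}\label{thm-cheeger}
Let $M_0$ be a closed orientable hyperbolic $N$-manifold, let $0\le k<\frac{N-1}2$, and let $\lambda>k(N-1-k)$. Then the finite covers $M$ with $\lambda_1(M)\ge\lambda$ expand small cochains up to degree $k$, and are topological $(k+1)$-expanders.
\end{thm}

For $k=0$ this is the familiar passage from a spectral gap to a Cheeger constant. The criterion also gives two unconditional results in rank one.

\begin{thm}\label{thm-rank-one}
\begin{enumerate}
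\item There is an infinite tower of closed congruence real hyperbolic $5$-manifolds which are topological $2$-expanders.
\item The finite covers of a closed octonionic hyperbolic manifold are topological $3$-expanders.
\end{enumerate}
\end{thm}

Here is the idea of the criterion. We push each $k$-simplex a distance $R$ along a random field of geodesics. The image can be covered by about $e^{kR}$ unit balls. If averaging over distance $R$ has norm much smaller than $e^{-kR}$ on functions of mean zero, then almost every simplex is likely to be pushed off the support of a given small cochain. A majority argument turns these random homotopies into one cochain $\beta$.

In higher rank the difficulty comes from the singular directions, where the averages decay slowly. We keep the geodesics away from the worst of these. This is possible for $k$ of order $n^2$, because an eigenvalue of multiplicity $r$ imposes about $r^2/2$ conditions on a symmetric matrix.

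Several of the ingredients are borrowed. The reduction to small cochains is from~\cite{KKL}. Averaging over random cones is due to Gromov~\cite{Gromov10}, and Section~\ref{sec-top} is a variant of his overlap argument (see also~\cite{DKW}). The closest earlier work is that of Fr\k{a}czyk and Lowe~\cite{FL1,FL2}. The idea of comparing a volume growth rate with the decay of matrix coefficients appears in~\cite{FL1}, where it is applied to minimal submanifolds. Division algebras are used to exclude highly non-tempered spectrum in~\cite{Clozel} and in the construction of Ramanujan complexes~\cite{LSV}.

Section~\ref{sec-cochains} contains two general lemmas. In Section~\ref{sec-symmetric} we state the criterion and verify it for division algebras. Section~\ref{sec-top} derives Theorem~\ref{thm-main} and Corollary~\ref{cor-systole} from Theorem~\ref{thm-iso}. The criterion is proved in Section~\ref{sec-proof}, and applied in rank one in Section~\ref{sec-rank-one}. Section~\ref{sec-middle} discusses what we are unable to prove.

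\section{Cochains and their supports}\label{sec-cochains}

From now on $M_0$ is a closed orientable locally symmetric manifold of non-compact type, and $M$ is a connected finite cover of it. The letter $C$ denotes constants which do not depend on $M$ or on the coefficient group. The quantities $\vol(M)$ and $|M(j)|$ agree up to such constants.

\subsection{From singular to simplicial chains}

Order the vertices of $M$, so that simplicial chains form a subcomplex of the singular chains. For a singular simplex $s$, let $L(s)$ be the smallest subcomplex containing its image. It lies within distance $C$ of that image.

\begin{lemma}\label{lem-psi}
There is a chain map $\psi$ from the singular to the simplicial integral chains of $M$ which is the identity on simplicial chains, and such that $\psi(s)$ is supported in $L(s)$ for every singular simplex $s$.
\end{lemma}

\begin{proof}
By induction on the dimension we construct $\psi(s)$, and a singular chain $E(s)$ in $L(s)$, with
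$$s-E(\partial s)=\psi(s)+\partial E(s).$$
By induction the boundary of the left side is the simplicial chain $\psi(\partial s)$. The singular complex of $L(s)$ is acyclic modulo its simplicial subcomplex, so $\psi(s)$ and $E(s)$ exist. Taking boundaries gives $\partial\psi(s)=\psi(\partial s)$. If $s$ is simplicial, we take $\psi(s)=s$ and $E(s)=0$.
\end{proof}

\subsection{Random perturbations}

The next lemma lets us pass from Hausdorff measure to counting simplices. Choose smooth vector fields $Y_1,\dots,Y_\ell$ on $M_0$ which span every tangent space, and lift them to $M$. For $p\in Q=[-1,1]^\ell$ put
$$\Psi(y,p)=\exp_y\Big(\sum_ip_iY_i(y)\Big).$$
The curvature is non-positive, so $\Psi(y,\cdot)$ is a submersion for every $y$.

\begin{lemma}\label{lem-crofton}
Let $0\le j\le d\le N$. Let $p:[0,1]^j\to Q$ be the multilinear interpolation of independent uniform points placed at the corners. For every compact $Z\subseteq M$, the expected number of $\sigma\in M(d-j)$ such that $\Psi(\sigma\times p([0,1]^j))$ meets $Z$ is at most $C\,\calH^{N-d}(Z)$.
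\end{lemma}

\begin{proof}
It suffices to prove the bound $Cr^{N-d}$ when $Z$ is a ball of radius $r\le1$. Only boundedly many $\sigma$ are close enough to contribute. The map $(y,t)\mapsto\Psi(y,p(t))$ is $C$-Lipschitz on the $d$-dimensional set $\sigma\times[0,1]^j$. If its image meets $Z$, then one of the points of a fixed net of size $Cr^{-d}$ is sent into the concentric ball of radius $2r$.

For fixed $t$, one of the interpolation weights is at least $2^{-j}$, so $p(t)$ has bounded density. Since $\Psi(y,\cdot)$ is a submersion, $\Psi(y,p(t))$ has bounded density too. So each point of the net lands in the ball with probability at most $Cr^N$.
\end{proof}

\section{Symmetric spaces and division algebras}\label{sec-symmetric}

\subsection{Symmetric spaces}

Write $M_0=\Gamma_0\backslash X$ and $X=G/K$, where $G$ is connected and semisimple, with finite center and no compact factors. Let $\fp$ be the tangent space at the base point. Every tangent space of $M$ is identified with $\fp$ up to the action of $K$. So $K$-invariant subsets of $\fp$ and $K$-equivariant self-maps of $\fp$ make sense in each of them, and are preserved by parallel transport.

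For $H\in\fp$, let $\tp(H)$ be the largest eigenvalue of $\mathrm{ad}(H)$, that is, the largest value of a root on $H$. Along the geodesic in direction $H$, the Jacobi equation splits into scalar equations $J''=a^2J$ with $0\le a\le\tp(H)$. Consequently, if $R\ge1$ and $w(t)$ is a vector field with $\tp(w(t))\le1$ along a curve $y(t)$, then
\begin{equation}\label{eq-jacobi}
\Big|\frac{d}{dt}\exp_{y(t)}(Rw(t))\Big|\le Re^R\big(|y'(t)|+|\nabla_tw(t)|\big).
\end{equation}

The {\em spherical averages} on $M=\Gamma\backslash X$ are the operators
$$T_Hf(\Gamma gK)=\int_Kf(\Gamma gk\exp(H)K)\,dk .$$
They commute with one another, and hence with averaging over a ball of $X$. Let $\|T_H\|_0$ be the norm of $T_H$ on the functions of mean zero in $L^2(M)$. On the $K$-fixed vectors of an irreducible unitary representation with spherical parameter $\nu$, the operator $T_H$ is the scalar $\varphi_\nu(\exp H)$. For $H$ in the closed positive Weyl chamber we have~\cite[Proposition 7.15]{Knapp}
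\begin{equation}\label{eq-spherical}
|\varphi_\nu(\exp H)|\le C(1+|H|)^C\exp\Big(\max_{w}\re(w\nu)(H)-\rho(H)\Big).
\end{equation}
Here $w$ runs over the Weyl group, $\rho$ is half the sum of the positive roots with multiplicities, and $C$ depends only on $G$.

\begin{definition}\label{def-mixing}
A family $\calM$ of finite covers of $M_0$ is {\em $k$-mixing} if there are
\begin{itemize}
\item a closed $K$-invariant set $B\subset\fp$ which is a finite union of submanifolds of codimension larger than $k$,
\item a locally Lipschitz $K$-equivariant map $r:\fp\setminus B\to\fp$,
\item constants $\kappa>k$ and $C$,
\end{itemize}
such that every $H$ in the image of $r$ satisfies $\tp(H)\le1$ and
$$\|T_{RH}\|_0\le Ce^{-\kappa R}\qquad\text{for all }R\ge1\text{ and }M\in\calM.$$
\end{definition}

Our main technical result is the following criterion. It is proved in Section~\ref{sec-proof}.

\begin{thm}\label{thm-criterion}
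A $k$-mixing family expands small cochains up to degree $k$.
\end{thm}

\subsection{The spectrum of congruence covers}

Let $D$ be any central division algebra of degree $n$ over $\Q$. All representations below have unitary central character. We write $\times$ for normalized parabolic induction, and $|\cdot|$ for the absolute value of the determinant or the reduced norm. We use three published results.

\begin{itemize}
\item[(A)] \cite{Badulescu,BR} For every irreducible automorphic representation $\pi'$ of $D^\times(\A)$ there is a discrete automorphic representation $\pi$ of $GL_n(\A)$ such that $\pi_v\cong\pi'_v$ where $D$ splits, and $\LJ(\pi_v)=\pm\pi'_v$ at the other places. The map $\LJ$ of Grothendieck groups sends a product of essentially square integrable representations to the product of their Jacquet--Langlands transfers if all of these exist, and to $0$ otherwise.
\item[(B)] \cite{MW} Such a $\pi$ is a quotient of $\sigma|\cdot|^{\frac{b-1}2}\times\sigma|\cdot|^{\frac{b-3}2}\times\dots\times\sigma|\cdot|^{\frac{1-b}2}$, where $n=ab$ and $\sigma$ is a cuspidal representation of $GL_a(\A)$. If $a=1$, then $\pi$ and $\pi'$ are characters.
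\item[(C)] \cite{LRS,MS} Every local component of $\sigma$ has the form $\delta_1|\cdot|^{t_1}\times\dots\times\delta_l|\cdot|^{t_l}$, where the $\delta_i$ are unitary and square integrable, and the $t_i$ are real with $|t_i|\le\frac12-\frac1{a^2+1}$.
\end{itemize}

Let $G$ be the group of elements of reduced norm one in $D\otimes\R$. Let $K_m$ be the principal congruence subgroup of level $m$ in $(\calO\otimes\widehat\Z)^\times$. Then $\Gamma(m)\backslash G$ is the identity component of the compact space $D^\times\backslash D^\times(\A)/\R_{>0}K_m$. We extend functions on this component by zero. A function of mean zero then becomes orthogonal to the automorphic characters, because these are constant on the component. Thus the non-trivial spectrum of $\Gamma(m)\backslash G$ comes from representations $\pi'$ which have a $K_m$-fixed vector and have $a\ge2$.

For the rest of this section let $D\otimes\R\cong M_n(\R)$.

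\begin{proposition}\label{prop-spectrum}
Every spherical parameter $\nu=(\nu_1,\dots,\nu_n)$ which occurs in the functions of mean zero on a congruence cover of $M_0$ satisfies
$$\sum_i|\re\nu_i|\le\frac{n(b(n)+2)}4 .$$
\end{proposition}

\begin{proof}
We may assume that the cover corresponds to $\Gamma(m)$. Take $\pi',\pi,\sigma$ as above, with $a\ge2$ and hence $b\le b(n)$. The representation $\pi_\infty=\pi'_\infty$ has an $SO(n)$-fixed vector. We may twist it by the sign of the determinant, which does not change $\nu$, and so assume that it has an $O(n)$-fixed vector.

By (B), $\sigma_\infty$ then has an $O(a)$-fixed vector. Hence all the $\delta_i$ in (C) are characters. The real parts of the coordinates of $\nu$ are therefore the numbers $t_i+\frac{b+1}2-j$, with $1\le i\le a$ and $1\le j\le b$. The sum of their absolute values is at most $a(\frac b2+\frac{b^2}4)=\frac{n(b+2)}4$.
\end{proof}

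\subsection{Avoiding the singular directions}

Here $\fp$ is the space of symmetric matrices of trace zero. If $H$ has eigenvalues $h_1\ge\dots\ge h_n$, then $\tp(H)=h_1-h_n$ and $\rho(H)=\frac12\sum_{i<j}(h_i-h_j)$.

\begin{proposition}\label{prop-mixing}
If $k\ge1$ satisfies \eqref{eq-range}, then the congruence covers of $M_0$ are $k$-mixing.
\end{proposition}

\begin{proof}
Choose an integer $s\ge0$ with $s\equiv n\pmod2$ and $s^2\le2k<(s+2)^2$. By \eqref{eq-range} we have $s<n$, so $t=\frac{n-s}2$ is a positive integer. Write $v_1\ge\dots\ge v_n$ for the eigenvalues of $v\in\fp$, and let
$$B=\{v\in\fp:\ v_t=v_{n+1-t}\}.$$
The matrices with prescribed eigenvalue multiplicities $m_1,\dots,m_l$ form a submanifold of codimension $\sum_i(\frac12m_i(m_i+1)-1)$. Every element of $B$ has an eigenvalue of multiplicity at least $s+2$. So $B$ is a finite union of submanifolds of codimension at least
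$$\frac{(s+2)(s+3)}2-1\ge\frac{(s+2)^2}2>k.$$

Let $\chi:\R\to[-\frac12,\frac12]$ be the nearest point projection. For $v\notin B$, let $r(v)$ be the trace zero part of the matrix
\begin{equation}\label{eq-clamp}
\chi\left(\frac{v-\frac12(v_t+v_{n+1-t})I}{v_t-v_{n+1-t}}\right).
\end{equation}
Eigenvalues are Lipschitz functions of $v$, and a Lipschitz function of a symmetric matrix is Lipschitz in the Hilbert--Schmidt norm. So $r$ is locally Lipschitz, and it is clearly $K$-equivariant.

The matrix \eqref{eq-clamp} has its $t$ largest eigenvalues equal to $\frac12$ and its $t$ smallest equal to $-\frac12$. Let $H=r(v)$. Then $\tp(H)=1$. In the sum defining $\rho(H)$, the pairs of extreme eigenvalues contribute $t^2$. Each of the $s$ middle eigenvalues contributes $t$ through its pairs with the extreme ones. Hence
$$\rho(H)\ge\frac{t^2+ts}2=\frac{n^2-s^2}8\ge\frac{n^2-2k}8 .$$
Since $\sum_i\re\nu_i=0$, we may evaluate $\re(w\nu)$ on \eqref{eq-clamp} instead of on $H$. Proposition~\ref{prop-spectrum} gives $\re(w\nu)(H)\le\frac18n(b(n)+2)$. By \eqref{eq-spherical},
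$$\|T_{RH}\|_0\le CR^Ce^{-\kappa_0R},\qquad\kappa_0=\frac{n^2-2k-n(b(n)+2)}8 .$$
The inequality $\kappa_0>k$ is exactly \eqref{eq-range}. Any $\kappa\in(k,\kappa_0)$ will do.
\end{proof}

Theorem~\ref{thm-iso} follows from Proposition~\ref{prop-mixing} and Theorem~\ref{thm-criterion}.

\section{From isoperimetric inequalities to topological expanders}\label{sec-top}

In this section $\calM$ is any family which expands small cochains up to degree $k<N$, with constants $\eta$ and $C$. We shall often use the case $\delta\alpha=0$ of Definition~\ref{def-small}: a cocycle $\alpha$ with $\|\alpha\|\le\eta$ equals $\delta\beta$ for some $\beta$ with $\|\beta\|\le C\|\alpha\|$.

\begin{proof}[Proof of Corollary~\ref{cor-systole}, for any such family]
The first item is immediate. For the second, suppose that $\|\delta\alpha\|\le\eta$. Then $\delta\alpha=\delta\beta$ with $\|\beta\|\le C\|\delta\alpha\|$, and $\alpha-\beta$ is a cocycle. If instead $\|\delta\alpha\|>\eta$, the claim holds because $\|\alpha\|$ is bounded.

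For the third item, let $Z$ be the support of the cycle. The Poincar\'e dual class comes from $H^j(M,M\setminus Z;A)$. So it is represented by a singular cocycle $z$ which vanishes on all simplices missing $Z$. By Lemma~\ref{lem-crofton} there is $p\in Q$ such that $\Psi(\sigma,p)$ meets $Z$ for at most $C\calH^{N-j}(Z)$ simplices $\sigma\in M(j)$. The map $\Psi(\cdot,p)$ is homotopic to the identity. Hence the simplicial cocycle $\sigma\mapsto z(\Psi(\sigma,p))$ represents the same non-zero class, and the first item applies to it.
\end{proof}

Now fix $1\le d\le k+1$, and use coefficients in $\F_2$. Let $\T=(\R/L\Z)^d$ be a torus, divided into a cubical grid, and let $[\T]$ be the sum of its $d$-cubes.

\begin{lemma}\label{lem-sweep}
There is $c>0$, independent of $M\in\calM$ and of the grid, with the following property. Let $P:C_j(\T)\to C^{d-j}(M)$, for $0\le j\le d$, be linear maps with $P\partial=\delta P$. Suppose that $P[\T]\ne0$, and that $P(v_0)=0$ for some vertex $v_0$. Then $\|P(\tau)\|\ge c$ for some cell $\tau$.
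\end{lemma}

\begin{proof}
Suppose that $\|P(\tau)\|\le\epsilon$ for all $\tau$, with $\epsilon$ small. For each $j$-cell $\tau$ we construct $J(\tau)\in C^{d-j-1}(M)$ with
$$\delta J(\tau)=P(\tau)+J(\partial\tau),\qquad\|J(\tau)\|\le C_j\epsilon .$$

Put $J(v_0)=0$, and proceed along a spanning tree of the grid. Suppose that $J(v)$ is defined and has norm at most $C\epsilon$, and let $e$ be an edge from $v$ to a new vertex $v'$. The cochain $\alpha=J(v)+P(e)$ has degree $d-1\le k$, norm at most $(C+1)\epsilon\le\eta$, and coboundary $P(v')$. Take $\beta$ as in Definition~\ref{def-small} and put $J(v')=\alpha-\delta\beta$. Then $\delta J(v')=P(v')$ and $\|J(v')\|\le C\|P(v')\|\le C\epsilon$. Thus the bound does not deteriorate along the tree.

For $j\ge1$, the cochain $P(\tau)+J(\partial\tau)$ is a cocycle of degree $d-j\le k$. Its norm is at most $(1+2dC_{j-1})\epsilon\le\eta$. So it has a primitive $J(\tau)$ of the required size. For $j=d$ this means that the cocycle is zero. Summing over the $d$-cubes, we get $P[\T]=J(\partial[\T])=0$, a contradiction.
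\end{proof}

\begin{thm}\label{thm-top}
The family $\calM$ consists of topological $d$-expanders for every $d\le k+1$.
\end{thm}

\begin{proof}
Let $f$ be a map as in Definition~\ref{def-top}. Take $L$ so large that the image of $f$ lies in the ball of radius $L/4$ about $0$, which we regard as a subset of $\T$.

We first explain how to produce maps $P$. Let $F$ be a continuous map from $M^{(d)}\times\T$ to this ball, and put $\phi(y,t)=F(y,t)-t\in\T$. Choose a singular cocycle $u$ which represents the generator of $H^d(\T,\T\setminus\{0\})$ and vanishes on all simplices missing $0$. Triangulate products of cells by shuffles, and put
$$P(\tau)(\sigma)=u\big(\phi_*(\sigma\times\tau)\big),\qquad\dim\sigma+\dim\tau=d .$$
Since $u$ is a cocycle, $P\partial=\delta P$. For every vertex $y$, the map $\phi(y,\cdot)$ is homotopic to $t\mapsto-t$, so $P[\T]$ is the constant function $1$. Moreover,
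\begin{equation}\label{eq-P}
P(\tau)(\sigma)=0\quad\text{unless}\quad F(\sigma\times\tau)\cap\tau\ne\emptyset .
\end{equation}
In particular $P$ vanishes at the vertices outside the ball. So Lemma~\ref{lem-sweep} applies.

{\em Overlap.} Suppose that every point lies in the images of at most $\epsilon|M(0)|$ of the $d$-simplices. These images are compact. Hence, if the grid is fine enough, every cell meets at most $\epsilon|M(0)|$ of them. Take $F(y,t)=f(y)$. Every simplex of $M^{(d)}$ is a face of a $d$-simplex, so \eqref{eq-P} gives $\|P(\tau)\|\le2^{d+1}\epsilon$ for all $\tau$. Therefore $\epsilon\ge2^{-d-1}c$.

{\em Waist.} Suppose that every fiber has $\calH^{N-d}$-measure at most $\epsilon|M(0)|$, where $\epsilon>0$. For a compact set $Z$, let $e_j(Z)$ be the expectation in Lemma~\ref{lem-crofton}. As closed balls $U$ shrink to a point $z\in\T$, the numbers $e_j(f^{-1}(U))$ decrease to $e_j(f^{-1}(z))\le C\epsilon|M(0)|$. By compactness of $\T$, a fine enough grid satisfies
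$$e_j(f^{-1}(\tau))\le2C\epsilon|M(0)|\qquad\text{for every $j$-cell }\tau .$$

Place independent uniform points of $Q$ at the vertices of the grid, and interpolate them multilinearly to a map $p:\T\to Q$. Take $F(y,t)=f(\Psi(y,p(t)))$. By \eqref{eq-P} and Markov's inequality, for every $\Lambda>0$ and every cell $\tau$, the event $\|P(\tau)\|>2C\Lambda\epsilon$ has probability at most $1/\Lambda$.

This event depends only on the points placed at the vertices of $\tau$, and at most $6^d$ cells share a vertex with $\tau$. Take $\Lambda=3\cdot6^d$. By the Lov\'asz local lemma, there is a choice of $p$ for which none of these events occurs. Lemma~\ref{lem-sweep} now gives $\epsilon\ge c/(2C\Lambda)$.
\end{proof}

Theorem~\ref{thm-main} follows from Theorems~\ref{thm-iso} and~\ref{thm-top}.

\section{Expansion of small cochains}\label{sec-proof}

In this section we prove Theorem~\ref{thm-criterion}. A $k$-mixing family is $j$-mixing for every $j\le k$, so it suffices to consider a cochain $\alpha\in C^k(M,A)$. Put
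$$\theta=\frac1{4(k+2)!}.$$
We shall choose three parameters $\epsilon$, $R$ and $\eta$, in this order. The constants $C$ may depend on $\epsilon$, but not on $R$. Constants which may depend on $R$ are written $C_R$.

\subsection{Random fields of geodesics}

Let $\Omega=\prod_{x\in M(0)}T_xM$, with the standard Gaussian measure. Let $\sigma$ be a simplex and let $\bom=(\omega_0,\dots,\omega_j)\in\Omega^{j+1}$. For $y\in\sigma$ with barycentric coordinates $(y_x)$, and for $s=(s_0,\dots,s_j)$ in the standard simplex $\Delta^j$, put
$$v(y,s)=\sum_{x\in\sigma(0)}\sum_{l=0}^jy_x\,s_l\,\Pi_{yx}\,\omega_l(x)\in T_yM .$$
Here $\Pi_{yx}$ is parallel transport along the geodesic from $x$ to $y$, computed in a lift of $\sigma$ to $X$. This formula is compatible with passing to faces of $\sigma$ and of $\Delta^j$. If $\bom$ is random, then $v(y,s)$ is a non-degenerate isotropic Gaussian vector for each fixed $(y,s)$. In particular its law is $K$-invariant.

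Let $\dim\sigma+j=k$. Call $\bom$ {\em regular} on $\sigma$ if $|\omega_l(x)|\le1/\epsilon$ for all $l$ and all vertices $x$ of $\sigma$, and $\dist(v(y,s),B)\ge\epsilon$ for all $(y,s)\in\sigma\times\Delta^j$.

\begin{lemma}\label{lem-regular}
There is $\epsilon>0$, independent of $M$ and $\sigma$, such that $\bom$ is regular on $\sigma$ with probability at least $1-\theta$.
\end{lemma}

\begin{proof}
Identify the tangent spaces along $\sigma$ with $\fp$ by a smooth family of elements of $G$. The map $(y,s,\bom)\mapsto v(y,s)$ is linear and onto in $\bom$, so it is a submersion. The preimage of $B$ therefore has codimension larger than $k=\dim(\sigma\times\Delta^j)$. Hence its projection to $\Omega^{j+1}$ has measure zero.

So almost surely the compact set $v(\sigma\times\Delta^j)$ has positive distance from $B$, and the probability of regularity tends to $1$ as $\epsilon\to0$. This probability depends only on the image of $\sigma$ in $M_0$, for which there are finitely many possibilities.
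\end{proof}

Fix this $\epsilon$. Choose a $K$-invariant Lipschitz function $\xi:\fp\to[0,1]$ with compact support in $\fp\setminus B$, such that $\xi(v)=1$ whenever $|v|\le1/\epsilon$ and $\dist(v,B)\ge\epsilon$. Then $u=\xi\cdot r$ extends by zero to a bounded Lipschitz $K$-equivariant map on $\fp$, with $\tp(u(v))\le1$. For $R\ge1$, and for $\sigma$ and $j$ of any dimensions, define
$$F_{\bom}:\sigma\times\Delta^j\times[0,1]\to M,\qquad F_{\bom}(y,s,t)=\exp_y\big(tR\,u(v(y,s))\big).$$
These maps are continuous and compatible with faces. They stay within distance $CR$ of $\sigma$.

\subsection{Most simplices escape the support}

Let $S$ be the closed neighborhood of radius $C_0$ of the union of the simplices in $\supp\alpha$, where $C_0$ bounds the diameters of all simplices. With $\psi$ as in Lemma~\ref{lem-psi}, the cochain $\alpha\circ\psi$ vanishes on every singular simplex which misses $S$.

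For $\dim\sigma\le k$ and $j=k-\dim\sigma$, let $p(\sigma)$ be the probability that $F_{\bom}(\sigma\times\Delta^j\times\{1\})$ meets $S$. Call $\sigma$ {\em exposed} if $p(\sigma)>2\theta$.

\begin{lemma}\label{lem-exposed}
The number of exposed simplices is at most
$$C(Re^R)^{2k}\big(\|\alpha\|^2+e^{-2\kappa R}\|\alpha\|\big)\,|M(0)| .$$
\end{lemma}

\begin{proof}
Let $S_1$ and $S_2$ be the closed neighborhoods of $S$ of radii $1$ and $2$. We normalize the measure on $M$ to have total mass one, so that $S_2$ has measure at most $C\|\alpha\|$. Split $1_{S_2}$ into its mean and a function of mean zero. For every $H$ in the image of $r$ we get
\begin{equation}\label{eq-L2}
\|T_{RH}1_{S_2}\|_{L^2}\le C\big(\|\alpha\|+e^{-\kappa R}\|\alpha\|^{1/2}\big).
\end{equation}

Fix a simplex $\sigma_0$ of $M_0$ of dimension at most $k$, and let $\sigma$ run over its lifts to $M$. If $\bom$ is regular on $\sigma$, then by \eqref{eq-jacobi} the map $F_{\bom}(\cdot,\cdot,1)$ is $CRe^R$-Lipschitz on the $k$-dimensional set $\sigma\times\Delta^j$. So there is a fixed net in $\sigma_0\times\Delta^j$, with at most $C(Re^R)^k$ points, with the following property. If $\bom$ is regular and the image meets $S$, then some lifted point of the net is sent into $S_1$.

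Let $(y_0,s)$ be a point of the net, and let $(y,s)$ be its lift to $\sigma\times\Delta^j$. The law $\mu$ of $r(v(y,s))$ is $K$-invariant and depends only on $(y_0,s)$. For regular $\bom$ we have $u(v(y,s))=r(v(y,s))$. Thus the probability that $\bom$ is regular and $F_{\bom}(y,s,1)\in S_1$ is at most
$$\int T_{RH}1_{S_1}(y)\,d\mu(H)\ \le\ \int UT_{RH}1_{S_2}(y)\,d\mu(H)=:q_{y_0,s}(\sigma).$$
Here $U$ is averaging over the unit ball of $X$. We have used that $1_{S_1}\le U1_{S_2}$ and that $U$ commutes with $T_{RH}$.

The unit balls about the lifts of $y_0$ have bounded overlap. Hence $\sum_y|Ug(y)|^2\le C|M(0)|\,\|g\|_{L^2}^2$ for every $g\in L^2(M)$, where $y$ runs over these lifts. By \eqref{eq-L2} and Minkowski's inequality, the sum $q$ of the functions $q_{y_0,s}$ over the net satisfies
$$\sum_\sigma q(\sigma)^2\le C(Re^R)^{2k}\big(\|\alpha\|^2+e^{-2\kappa R}\|\alpha\|\big)\,|M(0)| .$$
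By Lemma~\ref{lem-regular}, $p(\sigma)\le\theta+q(\sigma)$. So an exposed simplex has $q(\sigma)>\theta$. Apply Chebyshev's inequality and sum over $\sigma_0$.
\end{proof}

It is convenient to replace $\Omega$ by a finite sample. Draw many independent points of $\Omega$, and let $\Omega'$ be the resulting indexed set, with the uniform measure. By the law of large numbers for averages over tuples, we may choose $\Omega'$ so that the following holds:
\begin{equation}\label{eq-sample}
\parbox{0.82\textwidth}{if $\dim\sigma+j=k$ and $\sigma$ is not exposed, then $F_{\bom}(\sigma\times\Delta^j\times\{1\})$ meets $S$ for at most a $3\theta$-fraction of the tuples $\bom\in(\Omega')^{j+1}$.}
\end{equation}
The size of $\Omega'$ may depend on $M$ and $\alpha$. It will not enter any estimate.

\subsection{The majority argument}

Let ${\cal C}^{i,j}$ be the group of functions which assign to each $\bom\in(\Omega')^{j+1}$ an element of $C^i(M,A)$. We write their values as $g(\sigma;\bom)$. Let $\delta'$ be the coboundary in the second variable, that is, the alternating sum over the omission of one entry of $\bom$. The total differential on ${\cal C}^{i,j}$ is ${\bf d}=\delta+(-1)^i\delta'$. The {\em density} of $g$ at $\sigma$ is the fraction of the tuples $\bom$ with $g(\sigma;\bom)\ne0$.

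Triangulate $\sigma\times\Delta^j\times[0,1]$ by shuffles, map it to $M$ by $F_{\bom}$, and apply $\psi$. The two ends $t=0,1$ give chain maps $\Phi_0,\Phi_1$ into the simplicial chains of $M$. Their domain is the tensor product of the chain complexes of $M$ and of the tuples in $\Omega'$. The prisms give a chain homotopy $\Theta$ with $\Phi_1-\Phi_0=\partial\Theta+\Theta\partial$.

At $t=0$ the map $F_{\bom}$ is the projection to $\sigma$. So $\Phi_0(\sigma\otimes\bom)=\sigma$ if $j=0$. If $j>0$, then $\Phi_0(\sigma\otimes\bom)$ is a simplicial chain of dimension $\dim\sigma+j$ supported in $\sigma$, so it is zero.

Put $a=\alpha\circ\Phi_1$ and $h=\alpha\circ\Theta$, and let $a^i\in{\cal C}^{i,k-i}$ and $h^i\in{\cal C}^{i,k-1-i}$ be their components. Regard $\alpha$ as the element of ${\cal C}^{k,0}$ which does not depend on $\omega_0$. Then
\begin{equation}\label{eq-homotopy}
{\bf d}a=(\delta\alpha)\circ\Phi_1,\qquad a-\alpha={\bf d}h+(\delta\alpha)\circ\Theta .
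\end{equation}
There is $R'\le CR$ such that $\Phi_1(\sigma\otimes\bom)$ and $\Theta(\sigma\otimes\bom)$ are supported within distance $R'$ of $\sigma$.

Call a simplex of dimension at most $k$ {\em clean} if none of its faces, including itself, is exposed, and its distance from $\supp\delta\alpha$ is larger than $R'$. The clean simplices form a subcomplex.

\begin{lemma}\label{lem-decode}
There is $\beta\in C^{k-1}(M,A)$, supported within distance $R'$ of $\supp\alpha$, such that $\alpha=\delta\beta$ on every clean $k$-simplex.
\end{lemma}

\begin{proof}
We work on the clean subcomplex. There \eqref{eq-homotopy} reads ${\bf d}a=0$ and $a-\alpha={\bf d}h$. By \eqref{eq-sample}, each $a^i$ has density at most $3\theta$ at each simplex.

Put $g^{-1}=0$. For $0\le i\le k-1$ we construct $g^i\in{\cal C}^{i,k-1-i}$, of density at most $3\theta(i+2)!$ at each simplex, such that
\begin{equation}\label{eq-step}
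a^i=\delta g^{i-1}+(-1)^i\delta'g^i .
\end{equation}
Suppose that $g^{i-1}$ has been constructed, where $0\le i\le k$, and put $c^i=a^i-\delta g^{i-1}$. The density of $c^i$ at each simplex is at most
$$3\theta+(i+1)\cdot3\theta(i+1)!\le3\theta(i+2)! .$$
We claim that $\delta'c^i=0$. For $i=0$ this is a component of ${\bf d}a=0$. For $i\ge1$, the equation ${\bf d}a=0$ gives $\delta'a^i=(-1)^{i-1}\delta a^{i-1}$. By \eqref{eq-step} for $i-1$, the right side equals $\delta\delta'g^{i-1}$, and the claim follows.

Let $i<k$. For each $\sigma$, choose $\omega_\sigma\in\Omega'$ which minimizes the density of $c^i(\sigma;\omega_\sigma,\cdot)$, and put
$$g^i(\sigma;\bom)=(-1)^ic^i(\sigma;\omega_\sigma,\bom).$$
The minimum is at most the average, so $g^i$ satisfies the density bound. Since $\delta'c^i=0$, it also satisfies \eqref{eq-step}.

For $i=k$, the equation $\delta'c^k=0$ says that $c^k(\sigma;\omega_0)$ does not depend on $\omega_0$. Its density is at most $3\theta(k+2)!=\frac34$, so it is zero. Therefore $a^k=\delta g^{k-1}$, and
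$$\alpha=a^k-\delta h^{k-1}=\delta(g^{k-1}-h^{k-1}).$$
Fix any $\omega_0\in\Omega'$. Let $\beta=(g^{k-1}-h^{k-1})(\cdot\,;\omega_0)$ on the clean simplices, and let $\beta=0$ on the others. (For $k=0$ we have $\beta=0$.)

Finally, suppose that $\sigma$ is farther than $R'$ from $\supp\alpha$. Then $a$ and $h$ vanish at all faces of $\sigma$. By construction, so do the $g^i$. Hence $\beta(\sigma)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-criterion}}

Take $\beta$ from Lemma~\ref{lem-decode}. Then $\|\beta\|\le C_R\|\alpha\|$, and $\alpha-\delta\beta$ is supported on simplices which are not clean. Every exposed simplex is a face of boundedly many $k$-simplices. So Lemma~\ref{lem-exposed} gives
$$\|\alpha-\delta\beta\|\le CR^{2k}\big(e^{2kR}\|\alpha\|+e^{-2(\kappa-k)R}\big)\|\alpha\|+C_R\|\delta\alpha\| .$$
Since $\kappa>k$, we can fix $R$ so that $CR^{2k}e^{-2(\kappa-k)R}\le\frac14$. We then fix $\eta$ so that $CR^{2k}e^{2kR}\eta\le\frac14$. Whenever $\|\alpha\|\le\eta$, we obtain
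$$\|\alpha-\delta\beta\|\le\tfrac12\|\alpha\|+C_R\|\delta\alpha\| .$$

Replace $\alpha$ by $\alpha-\delta\beta$, which has the same coboundary, and repeat this as long as $\|\alpha\|>4C_R\|\delta\alpha\|$. Each step multiplies the norm by at most $\frac34$. So the process stops, and it stops at a cochain of norm at most $4C_R\|\delta\alpha\|$. The sum of all the cochains $\beta$ has norm at most $4C_R$ times the norm of the original $\alpha$. This proves Theorem~\ref{thm-criterion}, and with it Theorems~\ref{thm-main} and~\ref{thm-iso} and Corollary~\ref{cor-systole}.\qed

\section{Expansion in rank one}\label{sec-rank-one}

In rank one we take $B=\{0\}$ and $r(v)=v/\tp(v)$. The image of $r$ is a single $K$-orbit, and the condition on the codimension is $k<N$.

\begin{proof}[Proof of Theorem~\ref{thm-cheeger}]
In curvature $-1$ we have $\tp(H)=|H|$ and $\rho=\frac{N-1}2$. The spherical parameter $\nu$ is real or purely imaginary, and the corresponding eigenvalue is $\rho^2-\nu^2$. We have $k(N-1-k)=\rho^2-(\rho-k)^2$ and $k<\rho$. So the hypothesis gives $s<\rho-k$, depending only on $\lambda$, such that $|\re\nu|\le s$ throughout the non-trivial spectrum. By \eqref{eq-spherical} the family is $k$-mixing, with any $\kappa\in(k,\rho-s)$. Apply Theorems~\ref{thm-criterion} and~\ref{thm-top}.
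\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rank-one}]
(1) Let $D$ be a division algebra of degree $4$ over $\Q$, with invariant $\frac12$ at infinity and invariant $\frac14$ at two primes, one of which we call $p$. Its norm one group over $\R$ is $SL_2(\HH)\cong Spin(5,1)$. For $m\ge3$ prime to $p$, the group $\Gamma(m)$ defines a closed hyperbolic $5$-manifold. We claim that
$$\lambda_1\ge4-\Big(\frac{15}{17}\Big)^2>3$$
for all these manifolds. Theorem~\ref{thm-cheeger} with $k=1$ then applies to any tower of them.

Let $\pi'$ contribute to the non-trivial spectrum, and take $\pi$ and $\sigma$ as in (A) and (B), so that $a\ge2$. Since $p\nmid m$, the representation $\pi'_p$ is trivial on the units of the maximal order. It is therefore a unitary character, and it is the transfer of a twist of the Steinberg representation by a unitary character $\chi$. Hence $\pi_p$ has cuspidal support $\{\chi|\cdot|^{\pm1/2},\chi|\cdot|^{\pm3/2}\}$. If $b=2$, this forces $\sigma_p=\chi|\cdot|\times\chi|\cdot|^{-1}$, contrary to (C). So $b=1$ and $\pi$ is cuspidal.

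Write $\pi_\infty$ as in (C). Since $\LJ(\pi_\infty)\ne0$, it has two factors, both on $GL_2(\R)$. Thus $\pi'_\infty=\delta'_1|\cdot|^{t_1}\times\delta'_2|\cdot|^{t_2}$, where the $\delta'_i$ are unitary representations of $\HH^\times$ and $|t_i|\le\frac12-\frac1{17}$. As $\pi'_\infty$ is spherical, the $\delta'_i$ are characters. In this normalization $\rho=2$ corresponds to $t_1-t_2=2$. Hence $|\re\nu|=|t_1-t_2|\le\frac{15}{17}$, which proves the claim.

(2) The positive roots of $F_4^{-20}$ are $\gamma$ and $2\gamma$, and $\rho=11\gamma$. By Kostant's classification~\cite{Kostant}, every non-trivial irreducible spherical unitary representation has parameter $\nu=s\gamma$ with $|\re s|\le5$. If $\tp(H)=1$, then $\gamma(H)=\frac12$, and \eqref{eq-spherical} gives $\|T_{RH}\|_0\le CR^Ce^{-3R}$ for every cover. So the family is $2$-mixing, and Theorems~\ref{thm-criterion} and~\ref{thm-top} apply.
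\end{proof}

\section{The spectral hypothesis and the middle dimension}\label{sec-middle}

Some spectral hypothesis is needed to pass the rank. For even $n$, there are other cocompact lattices in $SL_n(\R)$ whose quotients contain homologically non-trivial totally geodesic submanifolds of codimension $n-1$~\cite{Schimpf}. In deep covers, the components of their preimages have sublinear volume. So the analogue of Corollary~\ref{cor-systole} already fails for these lattices when $j$ equals the rank.

Similarly, the threshold in Theorem~\ref{thm-cheeger} is sharp for $k=1$. Congruence hyperbolic manifolds of dimension $N\ge4$ have $\lambda_1\ge N-2$~\cite{BC}, and some towers of them contain non-separating hypersurfaces of sublinear volume~\cite{Millson}. These towers do not expand small cochains in degree one.

With the best possible spectrum, it is natural to expect expansion up to about the middle dimension. For real hyperbolic manifolds, Theorem~\ref{thm-cheeger} confirms this.

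\begin{cor}
Suppose that a closed orientable hyperbolic $N$-manifold has finite covers $M_i$ with $\liminf\lambda_1(M_i)\ge\frac{(N-1)^2}4$. Then they are topological $d$-expanders for every $d\le N/2$.
\end{cor}

We do not know whether such covers exist in high dimensions. For $SL_n(\R)$ we reach only one fifth of the dimension. The Ramanujan conjecture would not improve this ratio, since it changes only the linear term in \eqref{eq-range}. The loss is in Lemma~\ref{lem-exposed}, where every direction of a simplex is assumed to be stretched at the maximal rate.

Finally, for prime $n\ge13$, Corollary~\ref{cor-systole} includes cocycle expansion in the degree one less than the rank. For Ramanujan complexes this is the top degree, which was not reached in~\cite{KKL}. Our argument uses the additional dimensions of a symmetric space, and it does not settle that case for buildings.

\end{document}
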